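# A multiplicative cross norm and faithful additive entanglement measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rudolph built entanglement measures from the greatest cross norm. They detect every entangled state, but they are not additive and do not reduce to the entropy of entanglement on pure states. For any number of parties, we construct cross norms that detect every entangled state, decrease on average under all separable instruments, and are exactly multiplicative on all tensor products. From them we obtain two entanglement measures that are faithful, convex, additive, strongly superadditive, asymptotically continuous and monotone under separable instruments. One of them is also non-lockable.

## 1. Introduction

### Conventions

A system of $m\ge2$ parties has a finite-dimensional Hilbert space $\mathcal H=H_1\otimes\dots\otimes H_m$. Put $d=\dim\mathcal H/\max_i\dim H_i$. For two parties this is the smaller local dimension.

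We write $X\boxtimes Y$ for the tensor product of operators on two $m$-party systems, with party $i$ holding $H_i\otimes H_i'$. A bar denotes entrywise conjugation in a product basis, and $\Gamma$ denotes partial transposition. The maximally entangled state of Schmidt rank $\kappa$ is $\Phi_\kappa$. Logarithms are natural, and $D(\rho\|\sigma)=\operatorname{Tr}\rho(\log\rho-\log\sigma)$.

An operator is *separable* if it is a sum of products $w_1\otimes\dots\otimes w_m$ with $w_i\ge0$. A *separable instrument* is a finite family of maps
$$\Lambda_j(X)=\sum_lK_{jl}XK_{jl}^*,\qquad \sum_{j,l}K_{jl}^*K_{jl}=1,$$
in which every $K_{jl}$ is a product operator. This class strictly contains local operations with classical communication (LOCC).

A function $E\ge 0$ on states is

- *faithful* if it vanishes exactly on separable states;
- *monotone on average* if $\sum_jp_jE(\rho_j)\le E(\rho)$ whenever $\Lambda_j(\rho)=p_j\rho_j$ with states $\rho_j$;
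- *additive* if $E(\rho_1\boxtimes\rho_2)=E(\rho_1)+E(\rho_2)$ for all $\rho_1,\rho_2$;
- *strongly superadditive* if $E(\rho_{12})\ge E(\rho_1)+E(\rho_2)$ for every joint state of two systems with marginals $\rho_1,\rho_2$.

### What was known

The greatest cross norm is
$$\|X\|_\gamma=\inf\Big\{\sum_l\prod_i\|x_{li}\|_1:\ X=\sum_lx_{l1}\otimes\dots\otimes x_{lm}\Big\}.$$
The main theorem of Rudolph [1] says that $f(\|\rho\|_\gamma)$, for convex increasing $f$ with $f(1)=0$, satisfies his axioms (E0)–(E4). It is invariant under local embeddings, vanishes on separable states, is convex, and does not increase under LOCC. It is also faithful. Rudolph notes that his measure is not additive and differs from the entropy of entanglement on pure states.

Regula [3] proved monotonicity on average in a general framework. Arveson and Aniello [4] treated infinite dimensions. But $\|\cdot\|_\gamma$ is not multiplicative (Section 7). The trace norms of the partial transpose [5] and of the realignment [2] are multiplicative, but they miss entangled states.

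The table compares the best known entropic measures with the measure $E_-$ constructed here. A question mark means that I know of no proof or counterexample.

| | faithful | additive and strongly superadditive | monotone under separable instruments | non-lockable |
|---|---|---|---|---|
| squashed entanglement [6, 7] | yes | yes | ? | no |
| regularized relative entropy $E_R^\infty$ [9, 10] | yes | ? | yes | yes |
| regularized Rains bound $R^\infty$ [11–13] | no | yes | yes | yes |
| $E_-$ (this paper) | yes | yes | yes | yes |

Additivity of $R^\infty$ is due to Beigi, Rubboli and Tomamichel, and its strong superadditivity to Ao, Philip and Streltsov; see [13]. Sen and Lami [8] showed that squashed entanglement can exceed the entanglement cost $E_C^{\rm NE}$ under non-entangling (separability-preserving) channels. The reversed relative entropy of entanglement [15] is faithful and additive, but it is infinite on entangled pure states.

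### New results

The dual norm of $\|\cdot\|_\gamma$ is $\varepsilon(W)=\max|\langle a,Wb\rangle|$, where $a,b$ range over unit product vectors. Define
$$\nu(W)=\lim_{n\to\infty}\varepsilon\big((W\boxtimes\overline W)^{\boxtimes n}\big)^{1/2n},\qquad N(X)=\max_{\nu(W)\le1}|\operatorname{Tr}W^*X|.\tag{1}$$
Let $N_\theta$ be the complex interpolation norm between $N_0=\|\cdot\|_1$ and $N_1=N$. For states, put $E_\theta=\theta^{-1}\log N_\theta$.

**Theorem A.** Let $0<\theta\le1$.

1. $\|X\|_1\le N_\theta(X)\le\|X\|_\gamma$. In particular, $N_\theta$ is a cross norm.
2. $N_\theta(X\boxtimes Y)=N_\theta(X)N_\theta(Y)$ for all operators $X,Y$. The dual norm is also multiplicative.
3. $\sum_jN_\theta(\Lambda_jX)\le N_\theta(X)$ for every separable instrument.
4. A state $\rho$ is separable if and only if $N_\theta(\rho)=1$.
5. On bipartite pure states, $E_\theta$ is the Rényi entanglement entropy of order $1/(1+\theta)$.
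6. $N$ is the greatest conjugation-invariant family of cross norms whose duals are submultiplicative under $\boxtimes$. It dominates the trace norms of all partial transposes and realignments.

Thus $f(N_\theta)$ satisfies all of Rudolph's axioms, and $E_\theta$ is faithful, additive and monotone on average.

Next define
$$E_+(\rho)=\lim_{\theta\downarrow0}E_\theta(\rho),\qquad E_-(\rho)=\lim_{n\to\infty}\frac1n\min_{\sigma\ge0,\ N(\sigma)\le1}D(\rho^{\boxtimes n}\|\sigma).$$

**Theorem B.** These limits exist, and $0\le E_-\le E_+\le\log N\le\log d$.

1. Both measures are faithful, convex, and monotone on average under separable instruments.
2. Both are additive and strongly superadditive.
3. Both are asymptotically continuous. If $\delta=\frac12\|\rho-\sigma\|_1$, then
$$|E_-(\rho)-E_-(\sigma)|\le\delta\log d+(1+\delta)\log(1+\delta)-\delta\log\delta,$$
$$|E_+(\rho)-E_+(\sigma)|\le5\sqrt\delta\,\log(3d+1).$$
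4. $E_-$ is non-lockable: discarding a $q$-dimensional subsystem of one party lowers it by at most $2\log q$.
5. For two parties, both equal the entropy of entanglement on pure states. Moreover
$$\max(K_D,R^\infty)\le E_-\le E_R^\infty,\qquad E_\tau\le E_+\le E_C^{\rm NE},$$
where $K_D$ is the distillable key and $E_\tau$ is the tempered logarithmic negativity [14].

To my knowledge, no faithful multiplicative cross norm was known, and no measure with properties B1–B4 was known, even with monotonicity required only under LOCC.

The main new step is Section 2, which proves that both norms in (1) are multiplicative. Pairing an operator with its conjugate is familiar from additivity counterexamples [22]. Our use of characters is in the spirit of Strassen's asymptotic spectrum. The passage from $N$ to $E_-$ follows the method used for the Rains bound [12, 13].

## 2. A multiplicative dual pair of tensor norms

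In this section $W$ and $X$ are tensors in spaces $\mathcal V=\mathbb C^{d_1}\otimes\dots\otimes\mathbb C^{d_k}$. We call the factors *legs*, and $\boxtimes$ merges corresponding legs. Inner products are antilinear in the first argument. Put
$$\varepsilon(W)=\max\{|\langle W,x_1\otimes\dots\otimes x_k\rangle|:\|x_i\|=1\}.$$

Let $\mathcal P$ be the convex hull of the operators $a_1\otimes\dots\otimes a_k$ on $\mathcal V$ with $a_i\ge0$ and Hilbert–Schmidt norms $\|a_i\|_2\le1$. These sets are compact, and the family is closed under $\boxtimes$. Put
$$h(W)=\max_{P\in\mathcal P}\langle W,PW\rangle^{1/2}.$$
Then $\varepsilon\le h\le\|\cdot\|_2$ and $h(W\boxtimes W')\ge h(W)h(W')$.

Both $\varepsilon$ and $h$ are invariant under conjugation, permutations of the legs, and unitaries on individual legs. In particular, the order of the factors in a $\boxtimes$-product does not matter.

**Lemma 1.** We have $\varepsilon(W\boxtimes W')\le h(W)h(W')$ and $\varepsilon(W\boxtimes\overline W)=h(W)^2$.

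*Proof.* A unit vector $x_i$ in a merged leg is a matrix $c_i$ with $\|c_i\|_2=1$. With $C=c_1\otimes\dots\otimes c_k$,
$$\langle W\boxtimes W',x_1\otimes\dots\otimes x_k\rangle=\langle W,C\,\overline{W'}\rangle.$$
The singular value decomposition and Cauchy–Schwarz give
$$|\langle W,C\,\overline{W'}\rangle|^2\le\langle W,|C^*|W\rangle\,\langle\overline{W'},|C|\overline{W'}\rangle.$$
Both $|C|=\bigotimes_i|c_i|$ and $|C^*|$ lie in the respective sets $\mathcal P$. This proves the inequality. For $W'=\overline W$, maximizing over $c_i\ge0$ gives equality. ∎

**Proposition 2.** The limit $\nu$ in (1) exists and equals $\sup_nh(W^{\boxtimes n})^{1/n}$. It is a multiplicative norm, and $\nu\ge\varepsilon$. Every conjugation-invariant submultiplicative family $\nu'\ge\varepsilon$ satisfies $\nu'\ge\nu$.

*Proof.* By Lemma 1, the $n$-th term in (1) is $h(W^{\boxtimes n})^{1/n}$. By Fekete's lemma it converges to its supremum. Hence $\nu\ge h\ge\varepsilon$, and $\nu$ is supermultiplicative.

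Lemma 1 also gives
$$h(W\boxtimes\overline W)^2=\varepsilon\big(W^{\boxtimes2}\boxtimes\overline W^{\boxtimes2}\big)=h(W^{\boxtimes2})^2.$$
Using the lemma again,
$$h(W\boxtimes W')^2=\varepsilon\big((W\boxtimes\overline W)\boxtimes(W'\boxtimes\overline{W'})\big)\le h(W^{\boxtimes2})\,h(W'^{\boxtimes2}).$$
Replace $W,W'$ by their $n$-th powers, take $2n$-th roots, and let $n\to\infty$. This gives $\nu(W\boxtimes W')\le\nu(W)\nu(W')$.

Homogeneity is clear. Since $h$ is a norm and $h\le\nu$, expanding the power gives
$$h\big((W+W')^{\boxtimes n}\big)\le\sum_j\binom nj\nu(W)^j\nu(W')^{n-j}=\big(\nu(W)+\nu(W')\big)^n.$$
This proves the triangle inequality. The last claim follows from $\varepsilon((W\boxtimes\overline W)^{\boxtimes n})\le\nu'(W)^{2n}$. ∎

**Proposition 3.** The dual norm $N$ of $\nu$ is multiplicative.

*Proof.* Testing against products $W\boxtimes W'$ gives $N(X\boxtimes Y)\ge N(X)N(Y)$. For the converse, we identify $N$ with the regularization of a submultiplicative norm.

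*Step 1: the dual norm $\mu$ of $h$ is submultiplicative.* Let
$$\mathcal B=\{X\in\mathcal V:\ |X\rangle\langle X|\le P\text{ for some }P\in\mathcal P\}.$$
This set is compact and balanced. It is convex, because $X\mapsto|X\rangle\langle X|$ is convex for the operator order.

For $X\in\mathcal B$ we have $|\langle W,X\rangle|\le h(W)$. Conversely, let $P$ attain $h(W)>0$ and put $X=PW/h(W)$. Then $|X\rangle\langle X|\le P$ by Cauchy–Schwarz, and $\langle W,X\rangle=h(W)$. So $\mathcal B$ is the unit ball of $\mu$.

Inequalities between positive operators can be tensored. Hence $\mu(X\boxtimes Y)\le\mu(X)\mu(Y)$.

*Step 2: we claim that*
$$N(X)=\lim_{n\to\infty}\mu(X^{\boxtimes n})^{1/n}.\tag{2}$$
If $\nu(W)\le1$, then $|\langle W,X\rangle|^n\le h(W^{\boxtimes n})\mu(X^{\boxtimes n})\le\mu(X^{\boxtimes n})$. This proves "$\le$".

For "$\ge$", let $S_n$ be the average of all permutations of the $n$ copies in $\mathcal V^{\boxtimes n}$. Each permutation is a product of unitaries on the legs, so $S_n$ is a contraction for $\mu$. Let $\mathcal A$ be the $\ell_1$-direct sum of the normed spaces $(S_n\mathcal V^{\boxtimes n},\mu)$ for $n\ge0$, with $\mathbb C$ in degree zero. For $p,p'$ of degrees $n,n'$, put
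$$p\cdot p'=S_{n+n'}(p\boxtimes p').$$
By Step 1, $\mathcal A$ is a commutative unital Banach algebra.

The limit in (2) is the spectral radius of $X$ in $\mathcal A$. By Gelfand's theorem it equals $|\chi(X)|$ for some character $\chi$. On $\mathcal V$, write $\chi=\langle W,\cdot\rangle$. The tensors $Y^{\boxtimes n}$ span $S_n\mathcal V^{\boxtimes n}$, so $\chi=\langle W^{\boxtimes n},\cdot\rangle$ in degree $n$.

Characters are contractive. So for every $Z\in\mathcal V^{\boxtimes n}$,
$$|\langle W^{\boxtimes n},Z\rangle|=|\chi(S_nZ)|\le\mu(Z).$$
Thus $h(W^{\boxtimes n})\le1$ for all $n$, which means $\nu(W)\le1$. Hence $|\chi(X)|\le N(X)$, and (2) follows.

Step 1 and (2) give $N(X\boxtimes Y)\le N(X)N(Y)$. ∎

## 3. The norms on operators

Regard an operator on $\mathcal H$ as the tensor of its matrix entries, with $k=2m$ legs. Then $\langle W,X\rangle=\operatorname{Tr}W^*X$. The unit product tensors are the operators $|a\rangle\langle b|$ with unit product vectors $a,b$. By the singular value decomposition, their convex hull is the unit ball of $\|\cdot\|_\gamma$. So $\varepsilon,\nu,N$ agree with the definitions in Section 1, and $N\le\|\cdot\|_\gamma$. All three are invariant under taking adjoints.

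Split the legs into two groups and view $W$ as a matrix accordingly. The operator norm of this matrix dominates $\varepsilon$, is multiplicative, and is conjugation-invariant. By Proposition 2 it dominates $\nu$. Dually, $N$ dominates the corresponding trace norm. This covers $\|X\|_1$, the partial transposes and the realignments.

The dual of any cross norm dominates $\varepsilon$, so Proposition 2 also gives the maximality claim in A6. This proves A6.

Every unit vector is a sum of $d$ orthogonal product vectors, whose norms sum to at most $\sqrt d$. Therefore
$$\|X\|_1\le N(X)\le\|X\|_\gamma\le d\,\|X\|_1.\tag{3}$$

**Lemma 4.** Every separable instrument satisfies $\sum_jN(\Lambda_jX)\le N(X)$.

*Proof.* By duality, it suffices to show that $W=\sum_{j,l}K_{jl}^*W_jK_{jl}$ has $\nu(W)\le1$ whenever all $\nu(W_j)\le1$. Expand
$$(W\boxtimes\overline W)^{\boxtimes n}=\sum_\alpha K_\alpha^*Z_\alpha K_\alpha.$$
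Here the $K_\alpha$ are product operators with $\sum_\alpha K_\alpha^*K_\alpha=1$. Each $Z_\alpha$ is a $\boxtimes$-product of operators $W_j$ and $\overline{W_j}$, so $\varepsilon(Z_\alpha)\le\nu(Z_\alpha)\le1$.

For unit product vectors $a,b$, the vectors $K_\alpha a$ and $K_\alpha b$ are product vectors. Hence
$$\Big|\sum_\alpha\langle K_\alpha a,Z_\alpha K_\alpha b\rangle\Big|\le\sum_\alpha\|K_\alpha a\|\,\|K_\alpha b\|\le1.\qquad∎$$

For a state $\rho$, define
$$M(\rho)=\sup\{\operatorname{Tr}\rho\log W:\ W>0,\ \nu(W)\le1\}.$$
The choice $W=1$ gives $M\ge0$. Product choices $W_1\boxtimes W_2$ show that $M$ is strongly superadditive.

**Lemma 5.**

(a) If $0\le W\le W'$, then $\nu(W)\le\nu(W')$.

(b) If $W$ is separable, then $\nu(W)=\varepsilon(W)$.

(c) If $\rho$ is entangled, then $M(\rho)>0$.

*Proof.* For $W\ge0$, Cauchy–Schwarz gives
$$\varepsilon(W)=\max\{\operatorname{Tr}W\sigma:\ \sigma\text{ a separable state}\}.\tag{4}$$
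Applying (4) to the powers in (1) proves (a).

For (b) we use Piani's conditioning argument [9]. Let $W'\ge0$, and let $\sigma$ be a separable state of the joint system. Then $\operatorname{Tr}_{\mathcal H}[(W\boxtimes1)\sigma]$ is separable and has trace at most $\varepsilon(W)$. So $\varepsilon(W\boxtimes W')\le\varepsilon(W)\varepsilon(W')$. Iterating with $W$ and $\overline W$ gives (b).

For (c), choose a Hermitian $G$ with $\operatorname{Tr}G\rho>0$ and $\operatorname{Tr}G\sigma\le0$ for all separable $\sigma$. The identity is interior to the separable cone, because $1\pm g_1\otimes\dots\otimes g_m$ is separable for all Hermitian contractions $g_i$. So $W=1+tG$ is separable and positive definite for small $t>0$. By (b) and (4), $\nu(W)\le1$. For small $t$,
$$\operatorname{Tr}\rho\log W=t\operatorname{Tr}G\rho+O(t^2)>0.\qquad∎$$

## 4. Proof of Theorem A

Let $p_0,p_1$ be norms on a finite-dimensional complex space. Their interpolation norm is
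$$p_\theta(x)=\inf_F\max_{j=0,1}\sup_{t\in\mathbb R}p_j(F(j+it)).$$
The infimum runs over bounded continuous functions on the strip $0\le\operatorname{Re}z\le1$ that are holomorphic inside and have $F(\theta)=x$. We use the following standard facts [16].

- **(I1)** Interpolation commutes with duality and with finite $\ell_1$-sums. Interpolating the Schatten $q_0$- and $q_1$-norms gives the Schatten $q$-norm, where $1/q=(1-\theta)/q_0+\theta/q_1$.
- **(I2)** A linear or bilinear map that is contractive at both endpoints is contractive at $\theta$.
- **(I3)** The function $\theta\mapsto\log p_\theta(x)$ is convex on $[0,1]$.
- **(I4)** Let $\mathcal T_z$ be a bounded holomorphic family of linear maps on the closed strip. If it is contractive for the endpoint-$j$ norms on $\operatorname{Re}z=j$, for $j=0,1$, then $\mathcal T_\theta$ is contractive at $\theta$.

By (I1), the dual $\nu_\theta$ of $N_\theta$ interpolates between $\|\cdot\|_\infty$ and $\nu$. It is invariant under adjoints, as one sees by replacing $F(z)$ with $F(\bar z)^*$. From (3), (I2) and (I3),
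$$\|X\|_1\le N_\theta(X)\le\min\{N(X),\,d^\theta\|X\|_1\},\qquad\nu_\theta(W)\le\|W\|_\infty^{1-\theta}\nu(W)^\theta.\tag{5}$$

**A1** follows from (3) and (5).

**A2.** Propositions 2 and 3 and (I2) show that both $N_\theta$ and $\nu_\theta$ are submultiplicative. Submultiplicativity of either one implies supermultiplicativity of the other.

**A3.** The map $X\mapsto(\Lambda_jX)_j$ into the $\ell_1$-sum is contractive for the trace norm. By Lemma 4 it is also contractive for $N$. Apply (I1) and (I2).

**A4.** Separable states have $\|\rho\|_\gamma=1$, so $N_\theta(\rho)=1$. For the converse, by Lemma 5(c) it suffices to prove
$$E_\theta(\rho)\ge M(\rho).\tag{6}$$
Let $W>0$, $\nu(W)\le1$ and $c<\operatorname{Tr}\rho\log W$. Let $\Pi_n$ be the spectral projection of $W^{\boxtimes n}$ for $[e^{nc},\infty)$. Since $\Pi_n\le e^{-nc}W^{\boxtimes n}$, Lemma 5(a) gives $\nu(\Pi_n)\le e^{-nc}$. By (5) and A2,
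$$\operatorname{Tr}\Pi_n\rho^{\boxtimes n}\le e^{-n\theta c}N_\theta(\rho)^n.$$
The left side tends to 1 by the law of large numbers. Hence $E_\theta(\rho)\ge c$, which proves (6).

**A5.** View bipartite vectors as matrices, with Schatten norms $\|\cdot\|_q$. Consider the bilinear map $(\psi,\phi)\mapsto|\psi\rangle\langle\overline\phi|$. The trace norm and the operator norm of its value both equal $\|\psi\|_2\|\phi\|_2$.

The Schmidt decomposition gives $N(|\psi\rangle\langle\overline\phi|)\le\|\psi\|_1\|\phi\|_1$. Grouping the legs by party gives $\nu(|\psi\rangle\langle\overline\phi|)\le\|\psi\|_\infty\|\phi\|_\infty$.

Let $q=2/(1+\theta)$, with conjugate exponent $q'$. By (I1) and (I2),
$$N_\theta(|\psi\rangle\langle\psi|)\le\|\psi\|_q^2,\qquad\nu_\theta(|\phi\rangle\langle\phi|)\le\|\phi\|_{q'}^2.$$
Choosing $\|\phi\|_{q'}=1$ with $\langle\phi,\psi\rangle=\|\psi\|_q$ shows that the first inequality is an equality. If the reduced state has eigenvalues $p_i$, then
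$$N_\theta(|\psi\rangle\langle\psi|)=\Big(\sum_ip_i^{1/(1+\theta)}\Big)^{1+\theta}.$$
This is A5, and A6 was proved in Section 3. ∎

## 5. The measure $E_-$

Put $\mathcal F=\{\sigma\ge0:N(\sigma)\le1\}$ and $Q(\rho)=\min_{\sigma\in\mathcal F}D(\rho\|\sigma)$. The sets $\mathcal F$ are compact and convex, and they contain the separable states. By Proposition 3 they are closed under $\boxtimes$. So $Q$ is subadditive. Therefore $E_-(\rho)=\lim_nQ(\rho^{\boxtimes n})/n$ exists, is subadditive, and is at most $Q(\rho)$.

**Lemma 6.** $E_-(\rho)=\lim_nM(\rho^{\boxtimes n})/n$.

*Proof.* The Gibbs variational principle and the Golden–Thompson inequality give
$$D(\rho\|\sigma)\ge\operatorname{Tr}\rho\log W-\log\operatorname{Tr}W\sigma.$$
Hence $Q\ge M$.

For the converse, let $\mathcal C$ be the set of Hermitian operators in the unit ball of $N$. For $W\ge0$, Sion's minimax theorem and Lemma 5(a) give
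$$\max_{\sigma\in\mathcal F}\operatorname{Tr}W\sigma=\max_{\sigma\in\mathcal C}\inf_{Z\ge0}\operatorname{Tr}(W+Z)\sigma=\inf_{Z\ge0}\nu(W+Z)=\nu(W).$$

Write $\rho_n=\rho^{\boxtimes n}$ and $g(W,\sigma)=\operatorname{Tr}\rho_n\log W+1-\operatorname{Tr}W\sigma$. Since $1-x\le-\log x$, every $W>0$ satisfies
$$\min_{\sigma\in\mathcal F}g(W,\sigma)\le\operatorname{Tr}\rho_n\log\frac W{\nu(W)}\le M(\rho_n).$$
The function $g$ is concave in $W$ and affine in $\sigma$. By Sion's theorem, some $\sigma\in\mathcal F$ has $\sup_{W>0}g(W,\sigma)\le M(\rho_n)$. By averaging, we may take $\sigma$ invariant under permutations of the copies.

The permutation-invariant operators form an algebra of dimension at most $v=(n+1)^{(\dim\mathcal H)^2}$. So $\sigma$ has at most $v$ distinct eigenvalues. Let $\rho'$ be the pinching of $\rho_n$ by the spectral projections of $\sigma$. The pinching inequality $\rho_n\le v\rho'$ gives
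$$D(\rho_n\|\sigma)=D(\rho_n\|\rho')+D(\rho'\|\sigma)\le\log v+D(\rho'\|\sigma).$$
The supremum of $g(W,\sigma)$ over $W$ diagonal in a common eigenbasis of $\rho'$ and $\sigma$ is $D(\rho'\|\sigma)$. Hence $Q(\rho_n)\le M(\rho_n)+O(\log n)$. ∎

By Lemma 6, $E_-$ inherits strong superadditivity from $M$. It is therefore additive. Also $M\le E_-\le Q$, so $E_-$ is faithful. Applying (6) to $\rho^{\boxtimes n}$ gives $E_-\le E_\theta$.

**Convexity and monotonicity.** For a finite ensemble with Shannon entropy $H(p)$,
$$\sum_jp_jQ(\rho_j)-H(p)\le Q\Big(\sum_jp_j\rho_j\Big)\le\sum_jp_jQ(\rho_j).\tag{7}$$
The right inequality follows from joint convexity of $D$. The left one follows from the von Neumann entropy bound $S(\sum p_j\rho_j)\le\sum p_jS(\rho_j)+H(p)$.

Now let a separable instrument give $\Lambda_j\rho=p_j\rho_j$. Let $\sigma$ attain $Q(\rho)$, and put $q_j=N(\Lambda_j\sigma)$. By Lemma 4, $\sum_jq_j\le1$. Data processing gives
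$$Q(\rho)\ge\sum_{j:\,p_j>0}p_j\Big[\log\frac{p_j}{q_j}+D\Big(\rho_j\Big\|\frac{\Lambda_j\sigma}{q_j}\Big)\Big]\ge\sum_jp_jQ(\rho_j).\tag{8}$$

To pass to $E_-$, draw $j_1,\dots,j_n$ independently from $p$. We claim that
$$\frac1n\,\mathbb E\,Q(\rho_{j_1}\boxtimes\dots\boxtimes\rho_{j_n})\longrightarrow\sum_jp_jE_-(\rho_j).$$
The lower bound follows from $Q\ge E_-$ and additivity. For the upper bound, group equal factors and use subadditivity of $Q$. For each $\eta>0$ there is a constant $C_\eta$ such that $Q(\rho_j^{\boxtimes l})\le l(E_-(\rho_j)+\eta)+C_\eta$ for all $j,l$. This proves the claim.

Apply (7) and (8) to $n$ independent copies of the ensemble or instrument, and divide by $n$. In the limit, both hold with $E_-$ in place of $Q$. In particular, $E_-$ is convex and monotone on average.

**Continuity.** We use the Alicki–Fannes–Winter argument [21]. Write $\rho-\sigma=\delta(\tau-\tau')$ with states $\tau,\tau'$. Apply (7) for $E_-$ to both sides of
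$$\frac{\rho+\delta\tau'}{1+\delta}=\frac{\sigma+\delta\tau}{1+\delta}.$$
Together with $0\le E_-\le\log N\le\log d$, this gives the first bound in B3.

**Non-lockability.** Averaging over the $q^2$ Weyl unitaries on a local subsystem replaces it with an uncorrelated maximally mixed state. By (7) and local unitary invariance, this lowers $E_-$ by at most $2\log q$. Removing the uncorrelated subsystem is locally reversible, so it leaves $E_-$ unchanged. This proves B4.

## 6. The measure $E_+$

By (I3) and $N_0(\rho)=1$, the quantity $E_\theta(\rho)$ is nondecreasing in $\theta$. So $E_+$ exists, and $E_-\le E_+\le\log N$. In particular, $E_+$ is faithful. It is additive by A2.

Since $1\le N_\theta(\rho)\le d^\theta$, we also have
$$E_+(\rho)=\lim_{\theta\downarrow0}\frac{N_\theta(\rho)-1}\theta.\tag{9}$$
Convexity follows from (9) and the triangle inequality. Monotonicity on average follows from (9) and A3.

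**Strong superadditivity.** Let $d_1,d_2$ be the values of $d$ for the two systems. Choose Hermitian $W_i$ with $\nu_\theta(W_i)\le1$ and $\operatorname{Tr}W_i\rho_i=N_\theta(\rho_i)$. By (5) and duality, $\|W_i\|_\infty\le d_i^\theta$. Hence $(d_1^\theta-W_1)\boxtimes(d_2^\theta-W_2)\ge0$, and
$$N_\theta(\rho_{12})\ge\operatorname{Tr}\rho_{12}(W_1\boxtimes W_2)\ge d_2^\theta N_\theta(\rho_1)+d_1^\theta N_\theta(\rho_2)-(d_1d_2)^\theta.$$
The outer expressions both equal 1 at $\theta=0$. Comparing their right derivatives there gives $E_+(\rho_{12})\ge E_+(\rho_1)+E_+(\rho_2)$.

**Continuity.** We obtain $\rho$ by filtering an operator close to $\sigma$, and then place the filter in a holomorphic family of contractions.

*Step 1: the filter.* Let $\omega=\sigma+(\rho-\sigma)_+$. Then $\omega\ge\rho$ and $\operatorname{Tr}\omega=1+\delta$. By (5),
$$N_\theta(\omega)-\operatorname{Tr}\omega\le N_\theta(\sigma)-1+\delta(d^\theta-1).\tag{10}$$
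With inverses taken on the support of $\omega$, put
$$T=\omega^{-1/2}(\omega^{1/2}\rho\,\omega^{1/2})^{1/2}\omega^{-1/2}.$$
Then $T\omega T=\rho$. Operator monotonicity of the square root gives $0\le T\le1$. Consequently $\operatorname{Tr}\omega T\ge\operatorname{Tr}\omega T^2=1$.

*Step 2: the family.* Fix $r\in(0,1)$ and put
$$L=\log(3d+1),\qquad s=e^{-L\theta},\qquad\varphi(w)=\frac{r+w}{1+rw},\qquad\lambda=\varphi(s).$$
Take $\theta$ so small that $s>r$. Then $\varphi(-s)<0$. By continuity, for each $t\in[0,1]$ there is a $u$ with $|u|=1$ and $\operatorname{Re}\varphi(su)=\lambda t$. So there is a unitary $U$, a function of $T$, such that $V=\varphi(sU)$ has Hermitian part $\lambda T$.

For $|w|\le1$, define the commuting normal contractions
$$A(w)=\frac{\varphi(wU)+\varphi(wU^*)}2,\qquad B(w)=\frac{\varphi(wU)-\varphi(wU^*)}{2i}.$$
With $w=e^{-Lz}$, define a map into an $\ell_1$-sum by
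$$\mathcal T_z(X)=\big(A(w)XA(w),\ B(w)XB(w)\big).$$
This family is bounded and holomorphic on the closed strip.

*Step 3: the boundary estimates.* On $\operatorname{Re}z=0$, the parallelogram law gives $A^*A+B^*B=AA^*+BB^*=1$. For all vectors $x,y$, Cauchy–Schwarz then gives
$$\|Ax\|\|A^*y\|+\|Bx\|\|B^*y\|\le\|x\|\|y\|.$$
So $\mathcal T_z$ is contractive for the trace norm on rank-one operators, and hence on all operators.

On $\operatorname{Re}z=1$ we have $|w|=1/(3d+1)$. Since $\varphi(w)-r=(1-r^2)w/(1+rw)$, both $\|A-r\|_\infty$ and $\|B\|_\infty$ are at most $\eta=(1-r^2)/(3d)$. Therefore
$$\|AXA-r^2X\|_1+\|BXB\|_1\le3\eta\|X\|_1.$$
By (3),
$$N(AXA)+N(BXB)\le r^2N(X)+3d\eta\|X\|_1\le N(X).$$

*Step 4: interpolation.* By (I1) and (I4), $\mathcal T_\theta$ is contractive for $N_\theta$. At $z=\theta$ we have $A=\lambda T$, and $B$ is Hermitian with $B^2=|V|^2-\lambda^2T^2$. Applying the contraction to $\omega$ gives
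$$\lambda^2N_\theta(\rho)+\operatorname{Tr}\omega B^2\le N_\theta(\omega).$$
Equivalently,
$$\lambda^2\big(N_\theta(\rho)-1\big)\le N_\theta(\omega)-\operatorname{Tr}\omega+\operatorname{Tr}\omega(1-|V|^2).\tag{11}$$
From $sU=(V-r)(1-rV)^{-1}$ we obtain
$$1-|V|^2=\frac{1-s^2}{1-r^2}\,|1-rV|^2\le\frac{1-s^2}{1-r^2}\,(1+r^2-2r\lambda T).$$
Insert this and (10) into (11), divide by $\theta$, and let $\theta\downarrow0$. Then $\lambda\to1$ and $(1-s^2)/\theta\to2L$. By (9) and $\operatorname{Tr}\omega T\ge1$,
$$E_+(\rho)\le E_+(\sigma)+\delta\log d+2L\,\frac{(1+\delta)(1+r^2)-2r}{1-r^2}.$$
With $r=\tanh(t/2)$, the fraction equals $(1+\delta)\cosh t-\sinh t$. Its infimum over $t>0$ is $\sqrt{\delta(2+\delta)}$. Hence
$$E_+(\rho)-E_+(\sigma)\le(1+2\sqrt3)\sqrt\delta\,L\le5\sqrt\delta\,L.$$
Exchanging $\rho$ and $\sigma$ completes the proof of B1–B4.

## 7. Bipartite bounds and examples

### Proof of B5

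**Relative entropy bounds.** The set $\mathcal F$ contains the separable states. By A6 it is contained in the Rains set $\{\sigma\ge0:\|\sigma^\Gamma\|_1\le1\}$. So $R^\infty\le E_-\le E_R^\infty$.

**Key.** The distillable key is the best rate at which LOCC produces approximate private states [17]. A private state with $\kappa$ key values is supported in a projection
$$\Pi=U(\Phi_\kappa\boxtimes1)U^*,\qquad U=\sum_{i,j}|ij\rangle\langle ij|\otimes U_{ij},$$
with unitaries $U_{ij}$. Every separable state satisfies $\operatorname{Tr}\Pi\sigma\le1/\kappa$ [17].

This class of projections is closed under conjugation and $\boxtimes$, with $\kappa$ multiplying. So (4) gives $\nu(\Pi)\le1/\kappa$. If LOCC turns $\rho^{\boxtimes n}$ into $\rho'$, the choice $W=(1+\kappa\Pi)/2$ gives
$$nE_-(\rho)\ge M(\rho')\ge\operatorname{Tr}(\Pi\rho')\log\kappa-\log2.$$
Hence $K_D\le E_-$.

**Pure states.** By A5, $E_+$ is the entropy of entanglement. On pure states $K_D$ equals that entropy too, and $K_D\le E_-\le E_+$.

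**Cost.** There are separable states $\sigma_\pm$ with $\Phi_\kappa=\kappa\sigma_+-(\kappa-1)\sigma_-$ [18]. So a non-entangling channel $\Lambda$ satisfies $\|\Lambda(\Phi_\kappa)\|_\gamma\le2\kappa$. If $\Lambda(\Phi_\kappa)$ is within trace distance $\delta$ of $\rho^{\boxtimes n}$, then B2 and B3 give
$$nE_+(\rho)\le\log(2\kappa)+5\sqrt\delta\,\log(3d^n+1).$$
Hence $E_+\le E_C^{\rm NE}$.

**Tempered negativity.** By definition [14], $E_\tau(\rho)$ is the supremum of $\log\operatorname{Tr}W\rho$ over Hermitian $W$ with $\|W^\Gamma\|_\infty\le1$ and $\|W\|_\infty=\operatorname{Tr}W\rho$. Such a $W$ has $\nu(W)\le1$. By (5), $N_\theta(\rho)\ge(\operatorname{Tr}W\rho)^\theta$. So $E_+\ge E_\tau$, which completes the proof of Theorem B. ∎

### Examples

**The two measures differ.** Take the state $\omega_3=(\Delta-\Phi_3)/2$ of [14], where $\Delta=\sum_{i=1}^3|ii\rangle\langle ii|$. The operator $W=2\Delta-3\Phi_3$ is admissible for $E_\tau$, and $\operatorname{Tr}W\omega_3=2$. Hence
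$$E_-(\omega_3)\le D(\omega_3\|\Delta/3)=\log\tfrac32<\log2\le E_+(\omega_3).$$

**The greatest cross norm is not multiplicative.** We adapt an example of Vollbrecht and Werner [19]. Let $\alpha$ and $\beta$ be the normalized antisymmetric and symmetric projections on $\mathbb C^d\otimes\mathbb C^d$. The state $\beta$ is separable, and $\|\alpha\|_\gamma=2$ [2].

Let Alice hold $\Phi_d$ on $A_1A_2$, and let Bob hold $\Phi_d$ on $B_1B_2$. This product state is invariant under swapping both pairs $A_iB_i$, and each single swap has expectation $1/d$. Independent $U\otimes U$ twirls on the two pairs therefore give the separable state
$$p\,\alpha\boxtimes\alpha+(1-p)\,\beta\boxtimes\beta,\qquad p=\frac{d-1}{2d}.$$
Thus for $d\ge6$,
$$\|\alpha\boxtimes\alpha\|_\gamma\le\frac{2-p}p=\frac{3d+1}{d-1}<4=\|\alpha\|_\gamma^2.$$

**The new measures stay bounded away from zero on $\alpha$.** Let $P$ be the antisymmetric projection. Christandl, Schuch and Winter [20] showed that the reduced states of unit vectors in the range of $P^{\boxtimes n}$ have purity at most $(3/4)^{n+o(n)}$.

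By (4), $\varepsilon(P^{\boxtimes n})$ is the largest eigenvalue of any such reduced state. It is therefore at most the square root of the purity bound. Since $P$ is real, $\nu(P)\le\sqrt{3/4}$. Taking $W$ proportional to $P+t1$ in the definition of $M$, and letting $t\downarrow0$, gives
$$E_\pm(\alpha)\ge\tfrac12\log\tfrac43\qquad\text{for every }d.$$
In contrast, squashed entanglement, the Rains bound and the logarithmic negativity of $\alpha$ are all $O(1/d)$ [20].

### Limitations

The last example shows that $E_\pm$, unlike squashed entanglement, are not monogamous. Indeed, $\alpha$ is the two-party marginal of the $d$-party antisymmetric state, so monogamy would force $(d-1)E_\pm(\alpha)\le\log d$. The new quantities are defined by limits, and I claim no efficient algorithm for them. I do not know whether $E_-=E_R^\infty$.
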